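\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Sha}{\mathrm{III}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\title{Representation of Cubes by Nonsingular Cubic Forms\\ in Seven Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that a nonsingular cubic form in seven or more variables represents over $\Q$ every nonzero number that it represents over all $p$-adic fields. More generally, the Hasse principle holds for every nonsingular cubic form in eight variables that splits. Without a Riemann hypothesis, this was previously known from nine variables on. The proof uses polar quadrics to reach a sum of two binary forms, followed by a descent. It relies on the $3$-converse theorem for CM elliptic curves, which is proved in preprints of Fan--Wan and of OpenAI.
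\end{abstract}

\section{Introduction}
Fix a nonsingular cubic form $C\in\Z[X_1,\ldots,X_n]$ and an integer $N\neq0$. The subject of this paper is the equation
\begin{align}\label{goal}
C(x_1,\ldots,x_n)=Ny^3,
\end{align}
for which we establish the following local-global principle.

\begin{thm}\label{main}
Let $n\geq7$. If \eqref{goal} has a non-trivial solution in $\Q_p$ for every prime $p$, then it has a solution in integers with $y\neq0$.
\end{thm}

Thus the nonzero rational values of $C$ are determined by local conditions alone. In particular, a nonsingular form in seven variables with a non-trivial zero in every $\Q_p$ takes every nonzero rational value.

A form is said to \emph{split} if, after a rational linear substitution, it is a sum of two forms in disjoint non-empty sets of variables. Equation \eqref{goal} is the most difficult case of the next result.

\begin{thm}\label{split}
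Every nonsingular cubic form over $\Q$ in at least eight variables that splits satisfies the Hasse principle. If both summands have at least two variables, then five variables suffice.
\end{thm}

One input to both theorems is so far available only in preprints. It is the statement that an elliptic curve over $\Q$ with $j$-invariant $0$ and $3^\infty$-Selmer corank one has finite Tate--Shafarevich group. This follows from work of Fan and Wan \cite{FW} on CM curves. It is also a special case of the converse theorem of OpenAI \cite{OA}, which is proved by a different method and expounded in \cite{BT}. We use it once, through Lemma \ref{converse}. Everything else that the proofs quote is published.

The Hasse principle is conjectured for all nonsingular cubic forms in at least five variables. Heath-Brown \cite{HB10} proved it for ten or more variables and Hooley \cite{H9} for nine. Their results contain the case $n\geq8$ of Theorem \ref{main}. Hooley \cite{H8} later reached eight variables, but had to assume the Riemann hypothesis for a family of Hasse--Weil $L$-functions. For possibly singular forms, Browning \cite{Br} showed that thirteen variables guarantee a zero if the form splits, and Bonolis, Browning, Glas and Wang \cite{BBGW} have now shown that ten always do. Below nine variables the unconditional results concern much more special shapes. Examples are diagonal forms in seven variables \cite{Ba}, sums of four binary forms \cite{BW}, and forms with three conjugate singular points \cite{CTSa}.

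Our starting point was the paper of Grimmelt and Sawin \cite{GS}, who count the solutions of $C(\bm x)=y^2$ for $n\geq6$. Their argument, like that of \cite{H9}, succeeds by a small power of a logarithm. For one variable fewer, either argument would need cancellation in the sum over the moduli of the circle method, and this is where $L$-functions enter. When the square is replaced by a cube, the equation acquires an automorphism of order three. We exploit this to avoid the circle method altogether.

We look for a vector $\bm e$ and a two-dimensional space $L$, both rational, such that
\begin{align}\label{splitting}
C(z\bm e+\bm l)=C(\bm e)z^3+C(\bm l)\qquad(\bm l\in L).
\end{align}
On the span of $\bm e$ and $L$, equation \eqref{goal} asks for a common value of the two binary forms $Ny^3-C(\bm e)z^3$ and $C|_L$. Removing cross terms by solving equations of lower degree is an old device, used for instance by Brauer \cite{Bra}. The difficulty is to do it in seven variables without losing solubility at any prime. For given $\bm e$, the identity \eqref{splitting} says that $L$ is totally isotropic for a quadratic form in $n-1$ variables. We set this up in section \ref{secprep}.

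In section \ref{secloc} we show that, whenever \eqref{goal} is soluble over $\Q_p$, it is soluble on a subspace of the kind \eqref{splitting}. For $n=7$ this is not automatic, since a $p$-adic quadratic form in six variables need not have a totally isotropic plane. If $C$ has no $p$-adic zero, we argue with the lattice filtration of Springer \cite{Sp}. The prime $3$ needs a separate construction.

Section \ref{secadd} collects three results from the literature, and section \ref{secproof} contains the global argument. To solve $f=g$ for binary cubic forms $f$ and $g$, we choose a value $t$ of $f$ such that the curve $g=tw^3$ is everywhere locally soluble and its Jacobian has a $3$-Selmer group of order at most $3$. This strategy is due to Heath-Brown \cite{HB99} and Swinnerton-Dyer \cite{SD}, who obtained conditional results for diagonal forms. Heath-Brown and Moroz \cite{HBM} already used prime values of $f$ in this way for certain diagonal equations. We shrink the Selmer group one prime at a time, in the manner of Mazur and Rubin \cite{MR}. The descent is short because we can arrange that $g$ is not diagonalisable over $\Q$. Colliot-Th\'el\`ene and Skorobogatov \cite{CTSk} have recently combined Swinnerton-Dyer's method with the converse theorem for Kummer surfaces and quartic del Pezzo surfaces.

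\begin{rmk}
The method yields neither an asymptotic formula nor weak approximation. Nor does it settle the general form in eight variables, on which we see no way of finding a rational section of the shape $f=g$.
\end{rmk}

\begin{rmk}
For $n=6$ the quadratic form attached to $\bm e$ has five variables. The existence of $L$ then imposes a condition at the prime factors of $C(\bm e)$ and of the Hessian at $\bm e$, and we do not know how to meet all these conditions.
\end{rmk}

\begin{rmk}
Grimmelt and Sawin ask about integral solutions of $C(x_1,\ldots,x_9)=N$. Theorem \ref{main} answers the corresponding question for rational solutions with two variables fewer, but it gives no control of denominators.
\end{rmk}

\section{Preparation}\label{secprep}
By \cite{HB10} and \cite{H9} we may take $n=7$. We replace $C$ by $(6N)^3C/N$, so that from now on $N=1$ and the symmetric trilinear form $T$ with $T(\bm x,\bm x,\bm x)=C(\bm x)$ has integral coefficients. For a vector $\bm e$ we put
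\begin{align*}
Q_{\bm e}(\bm x)=T(\bm e,\bm x,\bm x),\qquad V_{\bm e}=\{\bm x: T(\bm e,\bm e,\bm x)=0\}.
\end{align*}
Let $\bm M(\bm e)$ be the matrix of $Q_{\bm e}$ and $H(\bm e)=\det\bm M(\bm e)$. Up to a constant factor, $H$ is the Hessian of $C$. If $C(\bm e)\neq0$, then $V_{\bm e}$ is the orthogonal complement of $\bm e$, and
\begin{align}\label{orth}
Q_{\bm e}\cong\langle C(\bm e)\rangle\perp Q_{\bm e}|_{V_{\bm e}}.
\end{align}

\begin{lem}\label{hessian}
The variety $J=\{(\bm x,\bm y)\in\A^{14}:\bm M(\bm x)\bm y=0\}$ has dimension at most $7$. The variety
\begin{align*}
Z=\{\bm e:\operatorname{rank}\bm M(\bm e)\leq5\}\cup\{\bm e: C(\bm e)=H(\bm e)=0\}
\end{align*}
has codimension at least $2$ in $\A^7$.
\end{lem}
\begin{proof}
As $C$ is nonsingular, the cone $J$ meets the seven-dimensional diagonal only at the origin. This gives the first claim, and hence the second for the first part of $Z$. For the other part, $C$ is absolutely irreducible and does not divide $H$, by \cite[Lemma 1]{H9}.
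\end{proof}

\subsection{Splitting pairs}
Let $k$ be $\Q$ or one of its completions. A \emph{splitting pair} $(\bm e,L)$ over $k$ consists of a vector $\bm e\in k^7$ with $C(\bm e)\neq0$ and a two-dimensional subspace $L\subset V_{\bm e}$ on which $Q_{\bm e}$ vanishes. Such a pair satisfies \eqref{splitting}. We call it \emph{soluble} if some value of $C$ on $k\bm e\oplus L$ is a nonzero cube. Over $\Q_p$ this is an open condition on the pair. We call $\bm e\in\Q_p^7$ \emph{good} if it belongs to a soluble splitting pair over $\Q_p$.

\begin{lem}\label{perturb}
Let $(\bm e,L)$ be a soluble splitting pair over $\Q_p$. Assume that $H(\bm e)\neq0$, or that every quadratic form on $L$ equals $Q_{\bm w}|_L$ for some $\bm w\in\Q_p^7$. Then the good vectors contain a non-empty open subset of $\Q_p^7$.
\end{lem}
\begin{proof}
In terms of a basis $\bm u,\bm v$ of $L$, splitting pairs are defined by the five equations
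\begin{align}\label{five}
T(\bm e,\bm e,\bm u)=T(\bm e,\bm e,\bm v)=0,\qquad T(\bm e,\bm u,\bm u)=T(\bm e,\bm u,\bm v)=T(\bm e,\bm v,\bm v)=0.
\end{align}
Suppose first that $L\cap\ker\bm M(\bm e)=0$, as is the case if $H(\bm e)\neq0$. By \eqref{orth} the linear forms $T(\bm e,\bm e,\cdot)$, $T(\bm e,\bm u,\cdot)$ and $T(\bm e,\bm v,\cdot)$ are independent. So the Jacobian matrix of \eqref{five} with respect to $(\bm u,\bm v)$ has rank $5$. By the implicit function theorem all vectors near $\bm e$ are good.

Now make the second assumption. Moving $\bm u$ and $\bm v$ in the direction of $\bm e$ changes the first two expressions in \eqref{five} arbitrarily, and does not change the last three to first order. Moving $\bm e$ changes the last three arbitrarily. Hence the solutions $(\bm e,\bm u,\bm v)$ near the given one form a $p$-adic manifold of dimension $16$. The triples for which $\bm v$ or some $\bm u+\mu\bm v$ lies in $\ker\bm M(\bm e)$ are contained in a variety of dimension at most $\dim J+7+1\leq15$. A small perturbation therefore brings us to the first case.
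\end{proof}

\subsection{Planes on the polar quadric}
If $C(\bm e)H(\bm e)\neq0$, then $Q_{\bm e}=0$ defines a smooth four-dimensional quadric $\mathcal Q_{\bm e}\subset\mathbb P(V_{\bm e})$. Over $\overline\Q$ it contains two families of projective planes.

\begin{lem}\label{planes}
There is a non-empty Zariski open set $\Omega\subset\A^7$, on which $CH\neq0$, with the following property. For $\bm e\in\Omega$, the restriction of $C$ to a general projective plane in $\mathcal Q_{\bm e}$ is a nonsingular ternary form.
\end{lem}
\begin{proof}
Let $I\subset\A^{14}$ be the scheme of pairs $(\bm x,\bm e)$ with
\begin{align*}
C(\bm x)=T(\bm x,\bm x,\bm e)=T(\bm x,\bm e,\bm e)=0.
\end{align*}
Let $I^\circ$ be the open part where $T(\bm x,\bm x,\cdot)$ and $T(\bm x,\bm e,\cdot)$ are independent. Differentiating the first equation in $\bm x$ and the other two in $\bm e$, we see that $I^\circ$ is smooth of dimension $11$. Every point of $I\setminus I^\circ$ has the form $(\bm x,\bm y+\mu\bm x)$ with $(\bm x,\bm y)\in J$, so $\dim(I\setminus I^\circ)\leq8$.

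For general $\bm e$, the fibre of $I^\circ$ is therefore smooth of dimension $4$, by generic smoothness, and the fibre of $I\setminus I^\circ$ has dimension at most $1$. The fibre of $I$ is the affine cone over $\mathcal Q_{\bm e}\cap\{C=0\}$. This scheme is thus a threefold with finitely many singular points. The special orthogonal group acts transitively on $\mathcal Q_{\bm e}$. By Kleiman's theorem \cite{Kl}, a general translate of a plane avoids the singular points and meets the threefold transversally.
\end{proof}

\section{Local Splittings}\label{secloc}
We now construct splitting pairs over the completions of $\Q$. Recall that the Witt index of a nondegenerate quadratic form is the dimension of its maximal totally isotropic subspaces.

\subsection{The real place and large primes}

\begin{lem}\label{real}
There is a non-empty open cone $U_\infty\subset\mathbb R^7$, on which $CH\neq0$, such that $Q_{\bm e}|_{V_{\bm e}}$ has Witt index at least $2$ for all $\bm e\in U_\infty$.
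\end{lem}
\begin{proof}
By Lemma \ref{hessian} there is a two-dimensional real subspace on which $H$ does not vanish identically and which meets $Z$ only at $0$. Follow a half circle in it from a point $\bm e$ with $H(\bm e)\neq0$ to $-\bm e$. The number of positive eigenvalues of $\bm M$ goes from some $r$ to $7-r$, and it changes by at most one across each of the finitely many zeros of $H$. So the signature $(3,4)$ occurs, and then it occurs on an open cone. We remove the zeros of $C$ and apply \eqref{orth}.
\end{proof}

\begin{lem}\label{large}
There is a $p_0$, depending only on $C$, such that the following holds for $p>p_0$. If $\bm e\in\Z_p^7$ satisfies $C(\bm e)H(\bm e)\neq0$ and its reduction does not lie in $Z(\F_p)$, then $\bm e$ is good.
\end{lem}
\begin{proof}
We may assume that $p>3$ and that $C$ is nonsingular over $\overline\F_p$. The lattice $V_{\bm e}\cap\Z_p^7$ then reduces to the hyperplane $\overline V\subset\F_p^7$ given by $T(\bm e,\bm e,\cdot)=0$. On $\overline V$ the reduction of $Q_{\bm e}$ has rank at least $5$. If $p\nmid C(\bm e)$ this follows from \eqref{orth}, and otherwise it follows from $p\nmid H(\bm e)$. In particular $Q_{\bm e}|_{V_{\bm e}}$ has Witt index at least $2$ over $\Q_p$.

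The cone $\mathcal K=\{Q_{\bm e}=0\}\subset\overline V$ is geometrically integral and normal. If $C$ were a cube in $\overline\F_p(\mathcal K)$, it would be the cube of a linear form on $\mathcal K$. We would then have
\begin{align*}
C=\ell_1^3+\ell_2Q_{\bm e}+T(\bm e,\bm e,\cdot)R
\end{align*}
with linear forms $\ell_1,\ell_2$ and a quadratic form $R$. The five forms on the right have a common non-trivial zero, which would be a singular point of $C$.

Hence the variety $y^3=C(\bm u)$, $\bm u\in\mathcal K$, is geometrically irreducible, and its degree is bounded. For large $p$ the Lang--Weil estimate \cite{LW} gives an $\F_p$-point on it for which $y\neq0$ and $\bm u$ is a smooth point of $\mathcal K$. We lift $\bm u$ to a zero of $Q_{\bm e}$ in $V_{\bm e}$. Then $C(\bm u)$ is a nonzero cube, and by Witt's theorem $\bm u$ lies in a totally isotropic two-dimensional subspace of $V_{\bm e}$.
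\end{proof}

\subsection{Forms with a $p$-adic zero}

\begin{lem}\label{isotropic}
If $C$ has a non-trivial zero over $\Q_p$, then the good vectors contain a non-empty open set.
\end{lem}
\begin{proof}
The $p$-adic zeros are Zariski dense in $C=0$. By Lemma \ref{hessian}, one of them, say $\bm a$, has $H(\bm a)\neq0$. On a small neighbourhood of $\bm a$ the square class of $H$ is constant, while $C$ takes all sufficiently small values. So we can find $\bm e$ and $c\neq0$ such that $C(\bm e)=c^3$ and $-cH(\bm e)$ is not a square. By \eqref{orth}, the determinant of $Q_{\bm e}|_{V_{\bm e}}$ is not in the square class of $-1$.

A nondegenerate form in six variables over $\Q_p$ of Witt index less than $2$ is the sum of a hyperbolic plane and the anisotropic quaternary form. Its determinant is therefore $-1$ up to squares. So $\bm e$ belongs to a splitting pair. The pair is soluble because $C(\bm e)=c^3$, and Lemma \ref{perturb} applies.
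\end{proof}

\subsection{Forms without a $p$-adic zero}
In this subsection $C$ has no non-trivial zero over $\Q_p$. Put $P(\bm x,\bm y)=3T(\bm x,\bm x,\bm y)$, so that
\begin{align*}
C(\bm x+t\bm y)=C(\bm x)+tP(\bm x,\bm y)+t^2P(\bm y,\bm x)+t^3C(\bm y).
\end{align*}
For independent $\bm x,\bm y$ this polynomial is irreducible, so its Newton polygon is a single segment. We obtain
\begin{align}\label{newton}
\ord_pP(\bm x,\bm y)\geq\tfrac23\ord_pC(\bm x)+\tfrac13\ord_pC(\bm y),
\end{align}
which is also true for dependent vectors. Consequently the compact open sets
\begin{align*}
\Lambda_i=\{\bm x\in\Q_p^7:\ord_pC(\bm x)\geq i\}
\end{align*}
are lattices, and $\Lambda_{i+3}=p\Lambda_i$. Write $W_i=\Lambda_i/\Lambda_{i+1}$ and $d_i=\dim_{\F_p}W_i$.

If all values of a linear or quadratic form on a lattice are divisible by $p^k$, then so are its coefficients. We use this freely together with \eqref{newton}. Take a basis of $\Lambda_i$ made up of vectors in $\Lambda_{i+1}$ and lifts of a basis of $W_i$. Each coefficient of $C$ is either $C(\bm b)$ or a coefficient of $P(\cdot,\bm b)$, for a basis vector $\bm b$. So $p^{-i}C$ has integral coefficients, and those involving a basis vector in $\Lambda_{i+1}$ are divisible by $p$. Thus $p^{-i}C$ reduces to a cubic form $C_i$ on $W_i$, and $C_i$ has no non-trivial zero. By Chevalley's theorem,
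\begin{align*}
d_i\leq3,\qquad d_0+d_1+d_2=7.
\end{align*}
In particular $d_j=3$ for some $j\in\{0,1,2\}$. For such $j$, a \emph{lift} of $W_j$ is a $\Z_p$-module $\Pi\subset\Lambda_j$ of rank three that maps onto $W_j$.

\begin{lem}\label{bijection}
Let $d_j=3$, let $\Pi$ be a lift of $W_j$, and let $\bm u,\bm v\in\Lambda_j$ be independent in $W_j$. Then
\begin{align*}
\bm w\mapsto p^{-j}P(s_1\bm u+s_2\bm v,\bm w)
\end{align*}
is an isomorphism from $\Pi$ onto the module of quadratic forms in $\Z_p[s_1,s_2]$.
\end{lem}
\begin{proof}
It suffices to prove injectivity modulo $p$. A plane cubic over $\F_p$ without rational points consists of three conjugate non-concurrent lines. So $C_j=\ell_1\ell_2\ell_3$ over $\overline\F_p$, with independent linear forms $\ell_i$. Modulo $p$, our map sends $\bm w$ to the restriction of
\begin{align*}
\ell_1(\bm w)\ell_2\ell_3+\ell_2(\bm w)\ell_1\ell_3+\ell_3(\bm w)\ell_1\ell_2
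\end{align*}
to the span of $\bm u$ and $\bm v$. On this span $C_j$ is irreducible over $\F_p$, so the $\ell_i$ are pairwise independent there. Their three products are then linearly independent, and the claim follows.
\end{proof}

\begin{lem}\label{unit}
Let $g$ be a binary cubic form over $\Z_p$ that is irreducible modulo $p$. Then $g=1$ has a solution in $\Z_p^2$ at which $\nabla g\not\equiv0\pmod p$.
\end{lem}
\begin{proof}
By Hensel's lemma it is enough to find such a solution modulo $p$. For $p\neq3$ the smooth cubic curve $g=y^3$ has an $\F_p$-point. It has $y\neq0$, and Euler's identity gives $\nabla g\neq0$. For $p=3$ the reduction of $g$ is not a cube, so one of its partial derivatives is a nonzero quadratic form. This form is nonzero at one of the four points of $\mathbb P^1(\F_3)$. There $g=\pm1$, and we change sign if necessary.
\end{proof}

\begin{lem}\label{anisotropic}
If $C$ has no non-trivial zero over $\Q_p$ but takes the value $1$, then the good vectors contain a non-empty open set.
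\end{lem}
\begin{proof}
By Lemmas \ref{perturb} and \ref{bijection} it suffices to find a soluble splitting pair $(\bm e,L)$ such that, for some $j$ with $d_j=3$, the space $L$ is spanned by two vectors of $\Lambda_j$ that are independent in $W_j$.

Suppose that $d_0=3$, and let $\Pi$ be a lift of $W_0$. The condition $Q_{\bm e}|_\Pi=0$ consists of six linear equations, so it has a solution $\bm e\neq0$. Take any two-dimensional $L\subset\Q_p\Pi\cap V_{\bm e}$. A basis of $L\cap\Pi$ is independent in $W_0$, and the pair is soluble by Lemma \ref{unit}.

From now on let $d_0\leq2$. We claim that there is a vector $\bm e_0$ with $C(\bm e_0)=1$ for which one of the following holds.
\begin{itemize}
\item[(a)] $p\neq3$, and $d_j=3$ for $j=1$ or $j=2$.
\item[(b)] $p=3$, $d_2=3$, and some lift $\Pi$ of $W_2$ satisfies $P(\bm e_0,\Pi)\subset9\Z_3$.
\item[(c)] $p=3$, $d_1=3$, and some $\bm r\in\Lambda_2$ satisfies $\ord_3P(\bm e_0,\bm r)=1$.
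\end{itemize}
Only $p=3$ needs comment. Note that $P(\bm e_0,\Lambda_2)\subset3\Z_3$. If $d_0=1$, then $d_1=d_2=3$, so (b) or (c) holds. If $d_0=2$, then by Lemma \ref{unit} we can choose $\bm e_0$ and $\bm r\in3\Lambda_0=\Lambda_3$ with $P(\bm e_0,\bm r)=3$. If now $d_1=3$, we have (c). If $d_2=3$, we subtract multiples of $\bm r$ from the basis vectors of a lift and obtain (b).

In all three cases we work with the quadratic form
\begin{align*}
\Phi_{\bm e}(\bm x)=3C(\bm e)P(\bm x,\bm e)-P(\bm e,\bm x)^2=9C(\bm e)Q_{\bm e}(\bm x'),\qquad \bm x'=\bm x-\frac{P(\bm e,\bm x)}{3C(\bm e)}\bm e\in V_{\bm e}.
\end{align*}
Put $j=2$ in case (b) and $j=1$ in case (c). We shall find $\bm e\in\bm e_0+\Lambda_1$ and $\bm u,\bm v\in\Lambda_j$, independent in $W_j$, such that
\begin{align}\label{aim}
\Phi_{\bm e}(s_1\bm u+s_2\bm v)=0\ \text{ identically},\qquad P(\bm e,\bm u),P(\bm e,\bm v)\in3p\Z_p,
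\end{align}
and such that $C$ takes a nonzero cube value on the span of $\bm e,\bm u,\bm v$. Then $\bm u',\bm v'$ are congruent to $\bm u,\bm v$ modulo $\Lambda_3$, and they span the required space $L$.

\medskip
\emph{Cases (a) and (b).} Let $\Pi$ be a lift of $W_j$, chosen as stated in case (b), and let $\bm u,\bm v$ be part of a basis of $\Pi$. Put $\bm l=s_1\bm u+s_2\bm v$ and $\bm e=\bm e_0+\bm w$ with $\bm w\in\Pi$. The congruences below are between polynomials in $s_1,s_2$ and the coordinates of $\bm w$. Since $\lceil2j/3\rceil=j$, the quadratic form $P(\cdot,\bm e_0)$ is divisible by $p^j$ on $\Pi$, and so is its bilinear form $6T(\bm e_0,\cdot,\cdot)$. Hence
\begin{align*}
P(\bm e,\bm l)=P(\bm e_0,\bm l)+6T(\bm e_0,\bm w,\bm l)+P(\bm w,\bm l)\equiv P(\bm e_0,\bm l)\pmod{p^j}.
\end{align*}
This is divisible by $p$ in case (a) and by $9$ in case (b). Similarly $C(\bm e)\equiv1$ modulo $p$ in case (a) and modulo $9$ in case (b), so $C(\bm e)$ is a cube. It follows that $\Phi_{\bm e}(\bm l)/(3p^j)$ has coefficients in $\Z_p$, and that
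\begin{align*}
\frac{\Phi_{\bm e}(\bm l)}{3p^j}\equiv\frac{\Phi_{\bm e_0}(\bm l)}{3p^j}+\frac{P(\bm l,\bm w)}{p^j}\pmod p.
\end{align*}
By Lemma \ref{bijection} and Hensel's lemma, the three coefficients of this binary form vanish for a suitable $\bm w\in\Pi$. This gives \eqref{aim}.

\medskip
\emph{Case (c).} Identify a lift $\Pi$ of $W_1$ with $\Z_3^3$. For $a=(x,z)\in\Z_3^3\times\Z_3$ put $\bm e=\bm e_0+x+z\bm r$. By \eqref{newton}, the terms $P(x,\bm r)$, $P(\bm r,\bm e_0+x)$ and $C(\bm r)$ are divisible by $9$. Therefore $C(\bm e)=1+3G(a)$, where $G$ is a polynomial over $\Z_3$ with
\begin{align*}
G(x,z)\equiv h(x)+z\,m(x)\pmod 3.
\end{align*}
Here $h$ is a cubic polynomial with leading form $C_1$, and $m$ has degree at most one with $m(0)\neq0$. Let $\lambda_a(b)$ and $\kappa_a(b)$ be the parts of $G(a+b)$ that are linear and quadratic in $b=(b_1,\ldots,b_4)$. If $\bm l\in\Pi+\Z_3\bm r$ is the vector with coordinates $b$, then
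\begin{align}\label{taylor}
P(\bm e,\bm l)=3\lambda_a(b),\qquad P(\bm l,\bm e)=3\kappa_a(b),\qquad \tfrac19\Phi_{\bm e}(\bm l)=C(\bm e)\kappa_a(b)-\lambda_a(b)^2.
\end{align}

We first work over $\F_3$. We look for a point $a$ with $m(x)\neq0$ and a two-dimensional space $B\subset\F_3^4$ on which $\lambda_a$ and $\kappa_a$ both vanish. Choose the basis of $\Pi$ so that $m=m_0+m_1x_3$. Then
\begin{align*}
\kappa_a(b)&=\alpha b_1^2+\beta b_1b_2+\gamma b_2^2+b_3\bigl(\ell(b_1,b_2,b_3)+m_1b_4\bigr),\\
\lambda_a(b)&=(b_1,b_2,b_3)\cdot\nabla h(x)+zm_1b_3+m(x)b_4,
\end{align*}
where $\alpha,\beta,\gamma$ and the linear form $\ell$ depend only on $x$. By Lemma \ref{bijection}, the affine map $x\mapsto(\alpha,\beta,\gamma)$ is bijective.

If $m_1=0$, we choose $x$ with $\alpha=\beta=\gamma=0$, put $z=0$, and take $B=\{b_3=\lambda_a(b)=0\}$.

Let $m_1\neq0$. The affine plane $m=0$ differs from at least one of the planes $\alpha=0$ and $\gamma=0$. By symmetry we may assume it differs from the first. Of the nine points with $\alpha=0$, at most three have $m=0$ and exactly three have $\beta=0$. So we can fix $x$ with $\alpha=0$ and $\beta m(x)\neq0$. Put $b_2'=\beta b_1+\gamma b_2$ and $b_3'=\ell+m_1b_4$. Then $b_2,b_2',b_3,b_3'$ are coordinates on $\F_3^4$, in which
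\begin{align*}
\kappa_a=b_2b_2'+b_3b_3',\qquad\lambda_a=c_2b_2+c_2'b_2'+c_3b_3+c_3'b_3'.
\end{align*}
Here $c_3'=m(x)/m_1\neq0$. Only $c_3$ depends on $z$, and it takes every value. We choose $z$ with $c_2c_2'+c_3c_3'=0$. Both forms then vanish on
\begin{align*}
B=\{c_3'b_3'=-c_2b_2,\ c_3'b_2'=c_2b_3\}.
\end{align*}

In either case $(0,0,0,1)\notin B$, because $m(x)\neq0$. A basis of $B$ therefore lifts to vectors $\bm u,\bm v\in\Pi+\Z_3\bm r$ that are independent in $W_1$. Fix these and a lift of $z$, and regard the three coefficients of $\frac19\Phi_{\bm e}(s_1\bm u+s_2\bm v)$ as polynomials in $x$. By \eqref{taylor} they vanish modulo $3$ at the chosen point. As $\lambda_a$ vanishes on $B$, their derivative there in the direction $\bm w\in\Pi$ is congruent to $\frac13P(s_1\bm u+s_2\bm v,\bm w)$. Lemma \ref{bijection} and Hensel's lemma give an exact zero in the same residue class, and \eqref{aim} follows.

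Finally, \eqref{taylor} gives $C(\bm e\pm\bm u)\equiv C(\bm e)\pm C(\bm u)\pmod9$. Since $C(\bm e)\equiv1\pmod3$ and $\ord_3C(\bm u)=1$, one of $C(\bm e)$, $C(\bm e+\bm u)$ and $C(\bm e-\bm u)$ is congruent to $1$ modulo $9$. It is therefore a cube.
\end{proof}

\section{Additional Results}\label{secadd}
The global argument needs three known results. The first is a form of Ekedahl's sieve.

\begin{lem}\label{sieve}
Let $Y\subset\A^m_{\Z}$ be a closed subscheme such that $Y_\Q$ has codimension at least $2$. Let $S$ be a finite set of primes containing all $p$ with $Y(\F_p)=\F_p^m$. For $p\in S$ let $U_p\subset\Q_p^m$ be non-empty and open, and let $U_\infty\subset\mathbb R^m$ be a non-empty open cone. Then there is a point of $\Q^m$ that lies in all these sets and that, for every $p\notin S$, is $p$-integral with reduction outside $Y(\F_p)$.
\end{lem}
\begin{proof}
After scaling by an integer composed of primes in $S$, we may assume that each $U_p$ contains a residue class in $\Z_p^m$ modulo a power of $p$. We shrink $U_p$ to this class and $U_\infty$ to a circular cone. By \cite[Lemmas 20 and 21]{PS}, the integral points with the stated properties have positive density.
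\end{proof}

The second is the theorem of Heath-Brown and Moroz \cite{HBM}.

\begin{lem}\label{primes}
Let $F$ be an irreducible binary cubic form with integral coefficients, and let $a,b,d$ be integers with $d\geq1$. If no prime divides all the values $F(x,y)$ with $(x,y)\equiv(a,b)\pmod d$, then infinitely many prime numbers occur among these values.
\end{lem}

The third is the consequence of the converse theorem mentioned in the introduction; compare \cite[Corollary 1.3]{CTSk}.

\begin{lem}\label{converse}
Let $E/\Q$ be an elliptic curve with $j$-invariant $0$. If $\#\Sel_3(E)\leq3$, then $\Sha(E)[3]=0$.
\end{lem}
\begin{proof}
The $3^\infty$-Selmer group has corank at most one. If the corank is zero, then $\Sha(E)[3^\infty]$ is finite. If it is one, then $L(E,s)$ has a simple zero at $s=1$, by \cite[Theorem 1.1]{FW} or by \cite[Theorem 1.1]{OA}. In that case $\Sha(E)$ is finite by the theorems of Gross--Zagier \cite{GZ} and Kolyvagin \cite{Ko}. In both cases Cassels' alternating pairing \cite{Ca} on $\Sha(E)[3^\infty]$ is nondegenerate. So the order of $\Sha(E)[3]$ is a square, and it is at most $3$.
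\end{proof}

\section{Proof of Theorems \ref{main} and \ref{split}}\label{secproof}
We first treat a single equation $f=g$, then a family of such equations, and finally apply this to the families provided by splitting pairs.

\subsection{Descent}

\begin{lem}\label{surface}
Let $f$ and $g$ be binary cubic forms over $\Q$ with nonzero discriminants $\Delta$ and $D$, and assume that $\sqrt D\notin\Q(\sqrt{-3},\sqrt\Delta)$. If
\begin{align}\label{fg}
f(x_1,x_2)=g(s_1,s_2)
\end{align}
has a non-trivial solution in every $\Q_p$, then it has one in $\Q$.
\end{lem}
\begin{proof}
We may assume that $f$ and $g$ have integral coefficients and are irreducible. For $t\neq0$ in $\Q$ or $\Q_p$, let $\Gamma_t$ be the plane cubic $g(s_1,s_2)=tw^3$. We recall the classical descent for such curves; see for example \cite{BES}. The Jacobian $E_t$ of $\Gamma_t$ has a $3$-isogeny $\varphi:E_t\to E_t'$, where
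\begin{align*}
E_t:\ Y^2=X^3+16Dt^2,\qquad E_t':\ Y^2=X^3-432Dt^2.
\end{align*}
The kernels of $\varphi$ and of its dual $\hat\varphi$ are generated by the points with $X=0$.

Let $A$ be the group of even permutations of the three zeros of $g$, and let $A'=\Hom(A,\mu_3)$. Galois acts on these through the quadratic characters of $\Q(\sqrt D)$ and $\Q(\sqrt{-3D})$ respectively. The zeros of $g$ form a torsor under $A$, whose class $\xi\in H^1(\Q,A)$ is nonzero. They are also the fixed points of the $\mu_3$-action on $\Gamma_t$, and as such they form a torsor under $\ker\varphi$. This identifies $\ker\varphi$ with $A$ and $\ker\hat\varphi$ with $A'$. Moreover, the class of $\Gamma_t$ as a torsor under $E_t$ is the image of $\xi$.

For $t\in\Q_p^\times$ let
\begin{align*}
\mathcal W_p(t)&=\ker\bigl(H^1(\Q_p,A)\to H^1(\Q_p,E_t)\bigr)\cong E_t'(\Q_p)/\varphi E_t(\Q_p),\\
\mathcal W_p'(t)&=\ker\bigl(H^1(\Q_p,A')\to H^1(\Q_p,E_t')\bigr)\cong E_t(\Q_p)/\hat\varphi E_t'(\Q_p).
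\end{align*}
These groups depend only on $t$ modulo cubes. They annihilate each other under the perfect local Tate pairing. If $p\nmid6D$ and $t$ is a unit, they are the groups of unramified classes. For these facts, and for the reciprocity law used below, see \cite[Chapter I]{Mi}. The real place plays no role, since $A$ has odd order.

Suppose that $q\nmid6D$ is prime and $\ord_qt=1$. Then
\begin{align}\label{vanish}
\Bigl(\frac{-3D}{q}\Bigr)=-1\ \Longrightarrow\ \mathcal W_q(t)=0,\qquad\Bigl(\frac Dq\Bigr)=-1\ \Longrightarrow\ \mathcal W_q'(t)=0\ \text{ and }\ \xi_q=0.
\end{align}
Indeed, a point of order $3$ on $Y^2=X^3+k$ has $X=0$ or $X^3=-4k$, and the latter is impossible if $\ord_qk=2$. So in the first case $E_t'(\Q_q)$ has no $3$-torsion, and is therefore $3$-divisible. In the second case the same holds for $E_t(\Q_q)$. Also in that case Frobenius acts on $A$ by $-1$, so the unramified class $\xi_q$ vanishes.

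\medskip
\emph{Step 1: local data.} A \emph{datum} consists of a finite set $S$ of primes, containing those that divide $6D\Delta$, and for each $p\in S$ a nonzero value $t_p$ of $f$ on $\Q_p^2$ with $\xi_p\in\mathcal W_p(t_p)$. Data exist. For the surface \eqref{fg} is smooth, so it has a $\Q_p$-point with $f\neq0$, and the value $t_p$ of $f$ at this point has $\Gamma_{t_p}(\Q_p)\neq\emptyset$.

Given a datum, let $\mathcal G\subset H^1(\Q,A)$ consist of the classes that lie in $\mathcal W_p(t_p)$ for $p\in S$ and are unramified elsewhere. Define $\mathcal G'\subset H^1(\Q,A')$ in the same way with $\mathcal W_p'(t_p)$. Both groups are finite, and $\xi\in\mathcal G$. We fix a datum for which $\#\mathcal G\cdot\#\mathcal G'$ is minimal.

\medskip
\emph{Step 2: we have $\mathcal G=\langle\xi\rangle$ and $\mathcal G'=0$.} Let $K_0$ be generated by $\sqrt{-3}$ and the splitting field of $f$, and put $K=K_0(\sqrt D)$. All quadratic subfields of $K_0$ lie in $\Q(\sqrt{-3},\sqrt\Delta)$, so $K\neq K_0$. The normal subgroup $\Gal(K/K_0)$ has order two and acts by $-1$ on $A$ and on $A'$. Hence $H^1(K/\Q,A)=H^1(K/\Q,A')=0$. Restriction therefore embeds $H^1(\Q,A)$ in $\Hom(\Gal(\overline\Q/K),A)$, and likewise for $A'$.

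Suppose that $\eta\in\mathcal G\setminus\langle\xi\rangle$, and represent $\xi$ and $\eta$ by cocycles. Choose $\sigma\in\Gal(\overline\Q/\Q)$ that fixes $\sqrt D$ but not $\sqrt{-3}$. After replacing $\sigma$ by $\sigma^3$, it also fixes a zero of $f$. The homomorphism $(\xi,\eta):\Gal(\overline\Q/K)\to A^2$ is surjective. Multiplying $\sigma$ on the left by an element of $\Gal(\overline\Q/K)$, we can thus arrange that $\xi(\sigma)=0$ and $\eta(\sigma)\neq0$. By Chebotarev's theorem there is a prime $q\notin S$ such that $f$ has a non-trivial zero modulo $q$ and
\begin{align*}
q\equiv2\pmod3,\qquad\Bigl(\frac Dq\Bigr)=1,\qquad\xi_q=0,\qquad\eta_q\neq0.
\end{align*}
The zero is simple, so $f$ takes a value $t_q$ with $\ord_qt_q=1$. Adjoining $q$ and $t_q$ gives a new datum, with groups $\mathcal G_1$ and $\mathcal G_1'$.

By \eqref{vanish} we have $\mathcal W_q(t_q)=0$. So $\mathcal G_1$ is a subgroup of $\mathcal G$ that does not contain $\eta$. Let $\zeta\in\mathcal G_1'$. The local pairings of $\eta$ and $\zeta$ vanish away from $q$, and by reciprocity they vanish at $q$ as well. The group $H^1(\Q_q,A)\cong\Hom(\Q_q^\times,\Z/3\Z)$ has order $3$, so it is generated by $\eta_q$. Hence $\zeta_q=0$ and $\zeta\in\mathcal G'$. This contradicts minimality.

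Now suppose that $0\neq\eta\in\mathcal G'$. The same construction, with $\sqrt{-3D}$ in place of $\sqrt D$, gives a prime $q\notin S$ such that $f$ has a simple zero modulo $q$, $q\equiv2\pmod3$, $(\frac{-3D}{q})=1$ and $\eta_q\neq0$. Choose $t_q$ as before. This time $(\frac Dq)=-1$, so \eqref{vanish} gives $\xi_q=0$ and $\mathcal W_q'(t_q)=0$. We again obtain a datum. With the roles of $A$ and $A'$ exchanged, the argument above shows that $\mathcal G_1'\subsetneq\mathcal G'$ and $\mathcal G_1\subset\mathcal G$. This is again a contradiction.

\medskip
\emph{Step 3: a global value of $f$.} By weak approximation on $\mathbb P^1$, there is a primitive integral vector at which the value of $f$ lies in $t_p\Q_p^{\times3}$ for all $p\in S$. After a unimodular substitution this vector is $(1,0)$. Write $f(1,0)=bc$, where $b>0$ is composed of primes in $S$ and $c$ is divisible by none of them. Put $d=36|D|\prod_{p\in S}p$. The form
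\begin{align*}
F(x,y)=b^{-1}f(x,bdy)
\end{align*}
is integral and irreducible, and $F\equiv cx^3\pmod d$.

The quadratic characters of $\Q(\sqrt D)$ and $\Q(\sqrt{-3D})$ are distinct non-trivial characters modulo $d$. So there is an integer $a$ coprime to $d$ such that both take the value $-1$ at $ca^3$. The values of $F$ at $(x,y)\equiv(a,0)\pmod d$ are not divisible by any $p\in S$. They have no common prime factor $p\notin S$ either, because $(x,bdy)$ runs through all residues modulo such a prime. By Lemma \ref{primes}, one of these values is a prime $\ell\notin S$.

The number $t=b\ell$ is a value of $f$. Since $\ell\equiv ca^3\pmod d$, it lies in $t_p\Q_p^{\times3}$ for all $p\in S$. Both cases of \eqref{vanish} apply to $\ell$, so $\mathcal W_\ell(t)=\mathcal W_\ell'(t)=0$ and $\xi_\ell=0$. The Selmer groups of the two isogenies therefore satisfy
\begin{align*}
\xi\in\Sel_\varphi(E_t)\subset\mathcal G=\langle\xi\rangle,\qquad\Sel_{\hat\varphi}(E_t')\subset\mathcal G'=0.
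\end{align*}
The exact sequence $\Sel_\varphi(E_t)\to\Sel_3(E_t)\to\Sel_{\hat\varphi}(E_t')$ gives $\#\Sel_3(E_t)\leq3$. The class of $\Gamma_t$ lies in $\Sha(E_t)[3]$, which is trivial by Lemma \ref{converse}. So $\Gamma_t$ has a rational point. As $g$ is irreducible, this point has $w\neq0$, and $t$ is a value of $g$.
\end{proof}

\subsection{Families of binary forms}

\begin{lem}\label{family}
Let $f$ be a binary cubic form over $\Q$ with discriminant $\Delta\neq0$. Let $g_\tau$ be a binary cubic form with coefficients in $\Q[\tau_1,\ldots,\tau_m]$ and discriminant $D(\tau)$. Assume the following.
\begin{itemize}
\item[(i)] The coefficients of $g_\tau$ have no non-constant common factor.
\item[(ii)] $D(\tau)$ is not a square in $\overline\Q[\tau]$.
\item[(iii)] For every $p$ there is a $\tau\in\Q_p^m$ such that $f(x_1,x_2)=g_\tau(s_1,s_2)$ has a solution in $\Q_p$ with $(x_1,x_2)\neq(0,0)$.
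\end{itemize}
Then there is a $\tau\in\Q^m$ with $D(\tau)\neq0$ for which $f=g_\tau$ has a non-trivial rational solution.
\end{lem}
\begin{proof}
We may assume that all coefficients are integral. Let $Y\subset\A^m_\Z$ be defined by the vanishing of the coefficients of $g_\tau$. By (i), $Y_\Q$ has codimension at least $2$. If $p\nmid6\Delta$ and $\tau\in\Z_p^m$ has reduction outside $Y(\F_p)$, then $g_\tau$ takes a unit value $t$. The curve $f=tw^3$ has good reduction and hence a $\Q_p$-point. So $f=g_\tau$ is non-trivially soluble in $\Q_p$.

Let $S_0$ consist of the primes dividing $6\Delta$ and those with $Y(\F_p)=\F_p^m$. At the solution in (iii) we have $\nabla f\neq0$, so it persists under small changes of $\tau$. For $p\in S_0$ we thus have a non-empty open set $U_p$ of parameters for which $f=g_\tau$ is non-trivially soluble.

Next take a large prime $q\notin S_0$ that splits completely in $\Q(\sqrt{-3},\sqrt\Delta)$, and a non-residue $\nu$ modulo $q$. By (ii) the variety $\nu w^2=D(\tau)$ is geometrically irreducible over $\F_q$, so by \cite{LW} it has a point with $w\neq0$. This gives a residue class $U_q\subset\Z_q^m$ on which $D(\tau)$ is a unit and not a square. In particular this class avoids $Y(\F_q)$.

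We apply Lemma \ref{sieve} with $S=S_0\cup\{q\}$ and $U_\infty=\mathbb R^m$. For the resulting $\tau$, the equation $f=g_\tau$ is everywhere locally soluble, and $\sqrt{D(\tau)}\notin\Q(\sqrt{-3},\sqrt\Delta)$ by the choice of $q$. Lemma \ref{surface} completes the proof.
\end{proof}

To verify (ii) we use the following observation. If $F$ is a nonsingular ternary cubic form over $\overline\Q$, then
\begin{align}\label{dual}
\operatorname{disc}F(s_1,s_2,\sigma_1s_1+\sigma_2s_2)\ \text{ is not a square in }\overline\Q[\sigma_1,\sigma_2].
\end{align}
Indeed, this polynomial has degree at most $6$, and it vanishes exactly on the affine part of the dual curve of $F$, which is an irreducible sextic.

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Recall that $n=7$ and $N=1$. Over each $\Q_p$ the form $C$ has a non-trivial zero or takes the value $1$. By Lemmas \ref{isotropic} and \ref{anisotropic} there is a non-empty open set $U_p$ of good vectors, and we may shrink it so that $U_p\subset\Omega$. Let $S$ be a non-empty finite set of primes containing all $p\leq p_0$ and all $p$ with $Z(\F_p)=\F_p^7$. We apply Lemma \ref{sieve} to $Z$, to the sets $U_p$ with $p\in S$, and to the cone of Lemma \ref{real}. Together with Lemma \ref{large}, this gives a rational vector $\bm e\in\Omega\cap U_\infty$ that is good at every prime.

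The form $Q_{\bm e}|_{V_{\bm e}}$ has Witt index at least $2$ over every completion of $\Q$. By the Hasse--Minkowski theorem and Witt cancellation, there are rational coordinates on $V_{\bm e}$ in which
\begin{align*}
Q_{\bm e}=X_1X_3+X_2X_4+\psi(X_5,X_6),
\end{align*}
where $\psi$ is a nondegenerate binary form. Write $\psi[\alpha,\beta]=\psi(\alpha+\beta)-\psi(\alpha)-\psi(\beta)$. For $\tau=(\alpha,\beta,\gamma)\in\A^2\times\A^2\times\A^1$ put $\gamma'=-\gamma-\psi[\alpha,\beta]$ and
\begin{align*}
\bm u_\tau=(1,0,-\psi(\alpha),\gamma,\alpha),\qquad\bm v_\tau=(0,1,\gamma',-\psi(\beta),\beta).
\end{align*}
The spans $L_\tau$ of $\bm u_\tau$ and $\bm v_\tau$ are exactly the totally isotropic two-dimensional subspaces on which $X_1$ and $X_2$ are independent. We check the hypotheses of Lemma \ref{family} for
\begin{align*}
f(y,z)=y^3-C(\bm e)z^3,\qquad g_\tau(s_1,s_2)=C(s_1\bm u_\tau+s_2\bm v_\tau).
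\end{align*}

By Lemma \ref{planes}, $C$ does not vanish identically on $\mathcal Q_{\bm e}$. So $C(\bm u_\tau)$ is a nonzero polynomial in $\alpha,\gamma$, and $C(\bm v_\tau)$ is a nonzero polynomial in $\beta,\gamma'$. A common factor can be written both as $R_1(\alpha,\gamma)$ and as $R_2(\beta,\gamma')$. Setting $\beta=0$ shows that $R_1$ depends only on $\gamma$. Setting $\alpha=0$ then gives $R_2(\beta,\gamma')=R_1(-\gamma')$. Hence $R_1(\gamma)=R_1(\gamma+\psi[\alpha,\beta])$, and $R_1$ is constant. This proves (i).

On a general projective plane in $\mathcal Q_{\bm e}$ the forms $X_1$ and $X_2$ are independent, and we complete them to coordinates $X_1,X_2,X'$. The line $X'=\sigma_1X_1+\sigma_2X_2$ in this plane is $\mathbb P(L_\tau)$, where $\tau$ is a polynomial function of $(\sigma_1,\sigma_2)$. So (ii) follows from Lemma \ref{planes} and \eqref{dual}.

The variety of lines on $\mathcal Q_{\bm e}$ is smooth and geometrically irreducible. The spaces $L_\tau$ with $\tau\in\Q_p^5$ are therefore $p$-adically dense among its $\Q_p$-points. Since $\bm e$ is good, some pair $(\bm e,L_\tau)$ is soluble over $\Q_p$. By \eqref{splitting} this gives a solution of $f=g_\tau$ with $y\neq0$, which is (iii).

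Lemma \ref{family} now yields $\tau\in\Q^5$ and rational numbers $y,z,s_1,s_2$, not all zero, such that
\begin{align*}
C(z\bm e+s_1\bm u_\tau+s_2\bm v_\tau)=y^3.
\end{align*}
Thus the smooth cubic hypersurface \eqref{goal} has a rational point. It is then unirational over $\Q$ by \cite{Kol}, and so it has a rational point with $y\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
Write the form as $F_1(\bm x)+F_2(\bm y)$, where $F_i$ is nonsingular in $n_i$ variables and $n_1\leq n_2$. Assume that it has a non-trivial zero in every $\Q_p$. The case $n_1=1$ is Theorem \ref{main}, so we may assume $n_1\geq2$ and $n_2\geq3$.

For all but finitely many $p$, the form $F_2$ has a non-trivial zero over $\Q_p$ and hence takes every value. For each remaining $p$, choose a $p$-adic zero $(\bm x_p,\bm y_p)$ of the whole form with $F_1(\bm x_p)\neq0$. Let $\bm x\neq0$ be a rational vector close to all these $\bm x_p$. Then $-F_2$ takes the value $F_1(\bm x)$ over every $\Q_p$.

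Let $f$ be the restriction of $F_1$ to a rational two-dimensional space containing $\bm x$. If its discriminant vanishes, then $f$ has a non-trivial rational zero and we are done. Otherwise we apply Lemma \ref{family} with
\begin{align*}
\tau=(\bm u,\bm v)\in\A^{2n_2},\qquad g_\tau=-F_2(s_1\bm u+s_2\bm v).
\end{align*}
Hypothesis (i) holds because $F_2(\bm u)$ and $F_2(\bm v)$ are coprime. Hypothesis (ii) follows from \eqref{dual}, since $F_2$ has a nonsingular plane section. Hypothesis (iii) holds by the choice of $\bm x$. The vectors $\bm u,\bm v$ given by the lemma are independent, because $D(\tau)\neq0$. So the solution of $f=g_\tau$ gives a non-trivial rational zero of $F_1+F_2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba} R.~C. Baker, Diagonal cubic equations II, \emph{Acta Arith.} 53 (1989), 217--250.
\bibitem{BES} M. Bhargava, N. Elkies and A. Shnidman, The average size of the 3-isogeny Selmer groups of elliptic curves $y^2=x^3+k$, \emph{J. London Math. Soc.} 101 (2020), 299--327.
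\bibitem{BBGW} D. Bonolis, T.~D. Browning, J. Glas and V.~Y. Wang, The Artin--Davenport conjecture on cubic forms, arXiv:2610.08226.
\bibitem{Bra} R. Brauer, A note on systems of homogeneous algebraic equations, \emph{Bull. Amer. Math. Soc.} 51 (1945), 749--755.
\bibitem{Br} T.~D. Browning, Rational points on cubic hypersurfaces that split off a form, \emph{Compos. Math.} 146 (2010), 853--885.
\bibitem{BW} J. Br\"udern and T.~D. Wooley, The addition of binary cubic forms, \emph{Philos. Trans. Roy. Soc. London Ser. A} 356 (1998), 701--737.
\bibitem{BT} A. Burungale and Y. Tian, Notes on the $p$-converse to the Gross--Zagier and Kolyvagin theorem for odd $p$, as announced by OpenAI, arXiv:2612.09147.
\bibitem{Ca} J.~W.~S. Cassels, Arithmetic on curves of genus 1. IV, \emph{J. reine angew. Math.} 211 (1962), 95--112.
\bibitem{CTSa} J.-L. Colliot-Th\'el\`ene and P. Salberger, Arithmetic on some singular cubic hypersurfaces, \emph{Proc. London Math. Soc.} 58 (1989), 519--549.
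\bibitem{CTSk} J.-L. Colliot-Th\'el\`ene and A.~N. Skorobogatov, Hasse principles from BSD for small Selmer corank, arXiv:2612.02859.
\bibitem{FW} Y. Fan and X. Wan, $p$-adic Waldspurger formula for non-split primes and converse of Gross--Zagier and Kolyvagin theorem, arXiv:2304.09806.
\bibitem{GS} L. Grimmelt and W. Sawin, Representation of squares by nonsingular cubic forms, \emph{Israel J. Math.} 242 (2021), 501--547.
\bibitem{GZ} B.~H. Gross and D.~B. Zagier, Heegner points and derivatives of $L$-series, \emph{Invent. Math.} 84 (1986), 225--320.
\bibitem{HB10} D.~R. Heath-Brown, Cubic forms in ten variables, \emph{Proc. London Math. Soc.} 47 (1983), 225--257.
\bibitem{HB99} D.~R. Heath-Brown, The solubility of diagonal cubic Diophantine equations, \emph{Proc. London Math. Soc.} 79 (1999), 241--259.
\bibitem{HBM} D.~R. Heath-Brown and B.~Z. Moroz, On the representation of primes by cubic polynomials in two variables, \emph{Proc. London Math. Soc.} 88 (2004), 289--312.
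\bibitem{H9} C. Hooley, On nonary cubic forms, \emph{J. reine angew. Math.} 386 (1988), 32--98.
\bibitem{H8} C. Hooley, On octonary cubic forms, \emph{Proc. London Math. Soc.} 109 (2014), 241--281.
\bibitem{Kl} S.~L. Kleiman, The transversality of a general translate, \emph{Compos. Math.} 28 (1974), 287--297.
\bibitem{Kol} J. Koll\'ar, Unirationality of cubic hypersurfaces, \emph{J. Inst. Math. Jussieu} 1 (2002), 467--476.
\bibitem{Ko} V.~A. Kolyvagin, Euler systems, in \emph{The Grothendieck Festschrift II}, Birkh\"auser, 1990, 435--483.
\bibitem{LW} S. Lang and A. Weil, Number of points of varieties in finite fields, \emph{Amer. J. Math.} 76 (1954), 819--827.
\bibitem{MR} B. Mazur and K. Rubin, Ranks of twists of elliptic curves and Hilbert's tenth problem, \emph{Invent. Math.} 181 (2010), 541--575.
\bibitem{Mi} J.~S. Milne, \emph{Arithmetic Duality Theorems}, second edition, BookSurge, 2006.
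\bibitem{OA} OpenAI, The Selmer converse for elliptic curves at every prime, preprint, 2026, \url{https://github.com/openai/math}.
\bibitem{PS} B. Poonen and M. Stoll, The Cassels--Tate pairing on polarized abelian varieties, \emph{Ann. of Math.} 150 (1999), 1109--1149.
\bibitem{Sp} T.~A. Springer, Some properties of cubic forms over fields with a discrete valuation, \emph{Indag. Math.} 17 (1955), 512--516.
\bibitem{SD} P. Swinnerton-Dyer, The solubility of diagonal cubic surfaces, \emph{Ann. Sci. \'Ecole Norm. Sup.} 34 (2001), 891--912.
\end{thebibliography}

\end{document}
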